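\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conjecture}[proposition]{Conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Real}{Re}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ob}{\mathbb{O}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
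\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\eL}{\mathfrak{e}}
\newcommand{\hL}{\mathfrak{h}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\qL}{\mathfrak{q}}
\newcommand{\uL}{\mathfrak{u}}
\newcommand{\wL}{\mathfrak{w}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Omb}{\overline{\Omega}}

\begin{document}

\title[Proper domains with large automorphism groups]{The classification of proper domains with large automorphism groups in flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider domains in a flag manifold $G/P$ which are bounded in an affine chart and whose boundary points are all limits of orbits of the automorphism group. When $G$ is simple of real rank at least two, we show that such a domain exists only if the unipotent radical of $P$ is abelian. If moreover $G/P$ is not a projective space, the domain is unique up to translation and is a symmetric space. We also prove the conjecture of van Limbeek and Zimmer that convex divisible domains are symmetric in every flag manifold of a simple group other than real projective space.
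\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected non-compact simple Lie group with trivial center, $P \lneq G$ is a parabolic subgroup, and $X=G/P$. For an open set $\Omega \subset X$, let $\Aut(\Omega)$ be its stabilizer in $G$. Our aim is to find all the bounded domains for which this group is large.

\begin{definition} A \emph{proper domain} is a non-empty connected open set $\Omega \subset X$ which is bounded in some affine chart. It is called
\begin{enumerate}
\item \emph{divisible} if a discrete subgroup of $\Aut(\Omega)$ acts co-compactly on it,
\item \emph{quasi-homogeneous} if $\Aut(\Omega)$ acts co-compactly on it,
\item \emph{almost-homogeneous} if each point of $\partial\Omega$ is in the closure of the $\Aut(\Omega)$-orbit of some point of $\Omega$.
\end{enumerate}
\end{definition}

Each condition implies the next. Zimmer~\cite[Theorem 1.5]{Z2018} proved that $X$ contains no quasi-homogeneous proper domain when $P$ is not maximal. We treat all parabolic subgroups, under the weakest of the three hypotheses.

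\subsection{Nagano spaces}

We say that $X$ is a \emph{Nagano space} if the nilradical $\uL$ of the Lie algebra of $P$ is abelian. This is a property of the pair $(G,P)$, and it forces $P$ to be maximal. In this case a Cartan involution $\tau$ gives a decomposition $\gL=\tau\uL\oplus\mathfrak{l}_P\oplus\uL$. Let $\varepsilon$ be the involution which is $1$ on $\mathfrak{l}_P$ and $-1$ on $\uL\oplus\tau\uL$. The fixed algebra of $\tau\varepsilon$ generates a subgroup of $G$, whose orbit through the base point of $X$ is a proper domain and a model of the non-compact symmetric space dual to $X$~\cite[Theorems 6.1 and 6.2]{N1965}. We call the $G$-translates of this orbit the \emph{standard domains}. They are homogeneous, divisible, and convex in a suitable chart.

By a \emph{projective space} we mean $\Kb P^n$ with $n\geq 2$ and $\Kb \in\{\Rb,\Cb,\Hb\}$, or the Cayley plane $\Ob P^2$, with $G$ the identity component of the collineation group. Equivalently, the restricted root system is $A_n$ with $n \geq 2$ and $P$ corresponds to an end of the diagram.

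\subsection{Groups of higher rank}

\begin{theorem}\label{thm:nagano}(see Section~\ref{sec:normals})
Suppose $G$ has real rank at least two. If $X$ contains an almost-homogeneous proper domain, then $X$ is a Nagano space.
\end{theorem}

\begin{theorem}\label{thm:main}(see Section~\ref{sec:main})
Suppose $G$ has real rank at least two and $X$ is not a projective space. Then every almost-homogeneous proper domain in $X$ is standard.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item No convexity or boundary regularity is assumed.
\item Both statements were conjectured by Galiay~\cite[Conjecture 1.9]{G2026}, with only spheres and real projective spaces as exceptions. Our additional exceptions are necessary, even for homogeneous domains; see Examples~\ref{ex:rank_one} and~\ref{ex:projective}.
\item For semisimple groups the problem reduces to the simple factors, by~\cite[Theorem 1.7]{Z2018} and its extension in~\cite{G2024}.
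\end{enumerate}
\end{remark}

\subsection{Divisible domains}

A \emph{convex divisible domain} is a divisible domain which is bounded and convex in some affine chart. The following problem comes from~\cite{vLZ2019} and~\cite[Conjecture 2.6]{Z2018}. Part (2) is its formulation in~\cite{G2026}.

\begin{conjecture}[van Limbeek and Zimmer]\label{conj} Suppose $X$ is not a real projective space.
\begin{enumerate}
\item Every convex divisible domain in $X$ is homogeneous.
\item If $X$ is not a conformal sphere, every divisible proper domain in $X$ is symmetric.
\end{enumerate}
\end{conjecture}

\begin{theorem}\label{thm:divisible}(see Section~\ref{sec:divisible})
Suppose $X$ is not a real projective space and $\Omega\subset X$ is a divisible proper domain. If $X$ is a conformal sphere, $\Hb P^n$, or $\Ob P^2$, assume also that $\Omega$ is a convex divisible domain. Then $X$ is a Nagano space and $\Omega$ is standard.
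\end{theorem}

This proves part (1) of the conjecture in full. It proves part (2) except in $\Hb P^n$ ($n\geq2$) and $\Ob P^2$. In those spaces we have not been able to remove the convexity assumption.

\subsection{$(G,X)$-structures}

\begin{corollary}
Suppose $G$ has real rank at least two and $X$ is not a projective space. If a closed connected $(G,X)$-manifold has developing image bounded in an affine chart, then $X$ is a Nagano space and the manifold is a quotient of a standard domain.
\end{corollary}

\begin{proof}
The developing image is a quasi-homogeneous proper domain, so it is standard and hence contractible. The developing map covers its image~\cite[Theorem 1.2]{Z2018}, so it is a diffeomorphism onto it.
\end{proof}

\subsection{The method}

The conormal of a ball touching $\partial\Omega$ from inside is a nilpotent element of $\gL$. We show that it is conjugate into the highest root space. With a theorem of Bony this gives Theorem~\ref{thm:nagano}. In a Nagano space each such conormal determines a face of $\partial\Omega$, and opposite faces project onto one another. Composing projections produces automorphisms of a face. These act properly, which forces linear relations among the conormals. Bony's theorem turns the relations into automorphisms of $\Omega$.

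Limits of automorphisms, faces, and lines are used in related ways in~\cite{Z2016,vLZ2019,G2024,G2026}. The compositions of projections are the projectivities of the theory of buildings, and the way we differentiate them was suggested by the commutator argument of Einsiedler and Katok~\cite{EK2003}.

\section{Examples and earlier rigidity results}

\subsection{Earlier results}

Theorem~\ref{thm:main} was proved by Galiay~\cite{G2024} for Shilov boundaries of Hermitian symmetric spaces of tube type, and by Chalumeau and Galiay~\cite{CG2024} for Einstein universes. Van Limbeek and Zimmer~\cite{vLZ2019} treated convex divisible domains in $\Gr_p(\Rb^{2p})$. Frankel's theorem~\cite{F1989} covers convex divisible domains when $G$ is complex. A proof of Conjecture~\ref{conj}(2) for complex Nagano spaces, by Galiay and Tholozan, is announced in~\cite{G2026}. That paper lists the real Grassmannians among the open cases.

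\subsection{Non-standard domains}

Real projective spaces contain many non-symmetric divisible domains~\cite{B2008}, and quasi-Fuchsian groups give such domains in the sphere. The other exceptions in our theorems are explained by two examples.

\begin{example}\label{ex:rank_one}
Let $X$ be the boundary of a complex, quaternionic, or octonionic hyperbolic space which is not a real hyperbolic space. Then $X$ is not a Nagano space. Identify the complement of a point with a nilpotent group $N$, and let $\chi:N\to\Rb$ be a non-zero continuous homomorphism. The complement of $\{\chi>0\}$ has interior, so this domain is proper. It is homogeneous under the group generated by $\ker\chi$ and the dilations.
\end{example}

\begin{example}\label{ex:projective}
Let $X=\Kb P^n$ be a projective space with $\Kb\neq\Rb$, and let $Q$ be a positive definite real quadratic form on $\Kb^{n-1}$. In an affine chart put
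\[
\Omega_Q=\{(z,w)\in\Kb\times\Kb^{n-1}:\Real z>Q(w)\}.
\]
An open set of hyperplanes $z=\sum c_iw_i+c_0$ misses $\Omega_Q$, so it is proper. Given $a\in\Kb^{n-1}$, choose $\phi_a(w)=\sum c_iw_i$ with $\Real\phi_a=2Q(a,\cdot)$. The collineations
\[
(z,w)\mapsto(z+\phi_a(w)+Q(a)+\zeta,\,w+a),\qquad \Real\zeta=0,
\]
together with the dilations $(t^2z,tw)$, act transitively on $\Omega_Q$. If $Q$ is not Hermitian, some line in $\{z=1\}$ meets $\Omega_Q$ in an ellipsoid which is not round. Then $\Omega_Q$ is not standard. Compare the $C^{1,1}$ examples in~\cite{Z2016}.
\end{example}

\section{Parabolic subgroups and limits of automorphisms}

Let $\kappa$ be the Killing form of $\gL$. Fix a Cartan involution $\tau$, a maximal abelian subspace $\aL$ of its $(-1)$-eigenspace, and a set $\Delta$ of simple restricted roots. Write $A=\exp\aL$, $\theta$ for the highest root, $\beta^\vee\in\aL$ for coroots, and $s_\beta$ for reflections. For $\Theta\subset\Delta$, let $R_\Theta$ be the standard parabolic subgroup whose Levi factor has simple roots $\Delta\setminus\Theta$. We take $P$ standard. Its Lie algebra $\pL$ is the sum of the non-negative eigenspaces of an element $E\in\aL$ on which each simple root is $0$ or $1$.

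Let $X^*=G/P^-$, where $P^-$ is the opposite subgroup, and let $x_0\in X$ and $\xi_0\in X^*$ be the base points. A point $x$ of $X$ or $X^*$ has a stabilizer $P_x$, with Lie algebra $\pL_x$ and nilradical $\uL_x=\pL_x^\perp$. If $A$ fixes $x$, then $\pL_x$ is defined by a Weyl conjugate $E_x$ of $E$, or of $-E$ when $x\in X^*$. We call $x\in X$ and $\xi\in X^*$ \emph{transverse} if their stabilizers are opposite. For $A$-fixed points this means $E_\xi=-E_x$. Let $Z_\xi$ be the set of points not transverse to $\xi$.

We use the following consequences of the Bruhat decomposition. Any two parabolic subgroups contain a common conjugate of $A$. A parabolic subgroup $R$ has one open and one closed orbit in each of $X$ and $X^*$; we denote the closed ones by $X_R$ and $X^*_R$. A point transverse to some point of a closed $R$-orbit lies in an open $R$-orbit.

For a domain $\Omega$ let $\Omega^*=\{\xi:Z_\xi\cap\Omega=\emptyset\}$. By~\cite[Proposition 3.1, Lemma 5.1, Corollary 5.3]{Z2018}, this set is compact, and it has interior exactly when $\Omega$ is proper. In that case $\Aut(\Omega)$ is closed and acts properly on $\Omega$.

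From now on $\Omega$ is an almost-homogeneous proper domain, $\Gamma=\Aut(\Omega)$, and $\hL$ is the Lie algebra of $\Gamma$. Let $\Omega^\sharp$ be the closure of the interior of $\Omega^*$. We freely replace $\Omega$ by a translate. Note that any $p\in\Omb$ is transverse to any interior point $\xi$ of $\Omega^*$, because $gp\in\Omega$ and $g\xi\in\Omega^*$ for a suitable $g$ near the identity.

\begin{lemma}\label{lem:hurwitz}
Suppose $D\subset\Omb$ is an open subset of $X_R$. If $\eta\in\Omega^\sharp$ is transverse to some point of $X_R$, then it is transverse to every point of $D$.
\end{lemma}

\begin{proof}
The orbit $R\eta$ is open, so there are $r_k\to1$ in $R$ with $r_k\eta$ interior to $\Omega^*$. For $y\in D$ and large $k$ we have $r_ky\in D$. So $r_ky$ is transverse to $r_k\eta$.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose $p\in\partial\Omega$. After a translation $p=x_0$, and there are $R=R_\Theta\neq G$ and an $A$-fixed point $\xi\in X_R^*$ such that:
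\begin{enumerate}
\item $\Omb$ contains a neighborhood of $p$ in $X_R$, and $\Omega^\sharp$ contains a neighborhood of $\xi$ in $X_R^*$.
\item $p\in Z_\xi$.
\item There are $g_n=h_na_nh_n'\in\Gamma$ converging on $\Omega$ to a map into $X_R$. Here $h_n\to h\in R$, $h_n'\to h'$, and $a_n\in A$ satisfies $\gamma(\log a_n)\to\infty$ for $\gamma\in\Theta$ and $\gamma(\log a_n)=0$ for $\gamma\in\Delta\setminus\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x\in\Omega$ and $g_n\in\Gamma$ with $g_nx\to p$. This sequence leaves every compact subset of $G$. Take Cartan decompositions, pass to a subsequence, and absorb the bounded coordinates into the outer factors. This gives $g_n=h_na_nh_n'$ with $a_n$ as in (3), $\Theta\neq\emptyset$, and $h_n\to h$, $h_n'\to h'$ in $G$. After a translation, $h=1$.

Let $R^-$ be opposite to $R$. On the open $R^-$-orbits, $a_n$ converges locally uniformly to submersions onto $X_R$ and $X_R^*$. The same holds for $a_n^{-1}$ with $R$ and $R^-$ exchanged. Take $\xi_1\in\Omega^*$ in the open $R$-orbit. Then $g_n^{-1}\xi_1$ converges to some $\xi_2\in\Omega^*$ with $h'\xi_2\in X^*_{R^-}$. Hence $h'\Omega$ lies in the open $R^-$-orbit, and $g_n$ converges locally uniformly on $\Omega$ to a submersion into $X_R\cap\Omb$ which sends $x$ to $p$. Similarly, limits of $g_n\eta$, for generic $\eta$ interior to $\Omega^*$, fill an open subset of $X_R^*$ contained in $\Omega^\sharp$. Pick $\xi$ in this set. By the Bruhat decomposition, an element of $R$ moves $p$ to $x_0$ and $\xi$ to an $A$-fixed point.

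Finally, $E$ and $E_\xi$ are conjugate to non-zero dominant elements under the Weyl group of $\Delta\setminus\Theta$, which fixes $\log a_n$. So both have positive inner product with $\log a_n$ for large $n$. Thus $E_\xi\neq-E$.
\end{proof}

The locally uniform convergence in this proof holds along a subsequence of any sequence in $\Gamma$. This shows that quasi-homogeneous domains are almost-homogeneous. Also, Lemma~\ref{lem:hurwitz} with $R=G$ and part (2) above show that
\begin{equation}\label{eq:regular}
\Omega\text{ is the interior of }\Omb.
\end{equation}

\section{Proof of Theorem~\ref{thm:nagano}}\label{sec:normals}

\begin{definition}
An \emph{inner normal} at $p\in\partial\Omega$ is a non-zero covector $\nu=d\phi(p)$, where $\phi$ is smooth near $p$, $\phi(p)=0$, and $\{\phi>0\}\subset\Omega$. Using $\kappa$, we view $\nu$ as an element of $\uL_p$.
\end{definition}

Small balls in $\Omega$ which touch $\partial\Omega$ show that inner normals exist at a dense set of boundary points. An inner normal at $p$ annihilates every smooth curve through $p$ which avoids $\Omega$. In particular $\kappa(\nu,\hL)=0$. Bony's invariance theorem is a converse.

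\begin{lemma}\cite[Th\'eor\`eme 2.1]{B1969}\label{lem:bony}
Let $v$ be a complete smooth vector field on an open set $O\subset X$. If all inner normals at points of $O\cap\partial\Omega$ annihilate $v$, then the flow of $v$ preserves $\Omega\cap O$.
\end{lemma}

\begin{proposition}\label{prop:normal}
Suppose $G$ has real rank at least two and $\nu$ is an inner normal at $p$. Normalize as in Lemma~\ref{lem:limit}. Then there is an indivisible root $\beta$ such that $s_\beta E=-E_\xi$ and
\begin{equation}\label{eq:ray}
\Ad(g)\nu\in\gL_\beta+\gL_{2\beta}\quad\text{for all $g\in P\cap R$ near the identity.}
\end{equation}
Moreover, $\nu\in\gL_\theta$.
\end{proposition}

\begin{proof}
For an indivisible root $\gamma$ of $\uL$, let
\[
\ell_\gamma=\exp(\gL_{-\gamma}+\gL_{-2\gamma})p\cup\{s_\gamma p\}.
\]
This is a compact $A$-invariant manifold with two $A$-fixed points. As $t\to\infty$, the flow $\exp(-tE_\xi)$ contracts $X\setminus Z_\xi$ to the $A$-fixed point transverse to $\xi$. So $\ell_\gamma\subset Z_\xi$ unless $s_\gamma E=-E_\xi$. This exception occurs for at most one $\gamma$.

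If $g\in P\cap R$ is near the identity, then $g^{-1}\xi\in\Omega^*$. So for every non-exceptional $\gamma$, the manifold $g^{-1}\ell_\gamma$ passes through $p$ and avoids $\Omega$. Hence $\Ad(g)\nu$ is orthogonal to $\gL_{-\gamma}+\gL_{-2\gamma}$. As $\nu\neq0$, an exceptional root $\beta$ exists and~\eqref{eq:ray} holds.

The Lie algebra of $P\cap R$ contains all positive root spaces. Differentiating~\eqref{eq:ray} gives $[\gL_\gamma,\nu]=0$ for every simple root $\gamma\neq\beta$. If $\beta$ were simple, a neighbor $\gamma$ in the Dynkin diagram would have $\beta(\gamma^\vee)<0$, and so $[\gL_\gamma,\nu]\neq0$. Hence $\beta$ is not simple, and $\nu$ commutes with all positive root spaces. Thus $\nu\in\gL_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nagano}]
The eigenspaces of $\ad E$ with eigenvalue at least $-1$ define a $G$-invariant bracket generating distribution on $X$. If $\uL$ is not abelian, then $\theta(E)\geq2$. By Proposition~\ref{prop:normal}, every inner normal then annihilates this distribution. By Lemma~\ref{lem:bony} the flows of its sections preserve $\Omega$. Chow's theorem gives $\Omega=X$, which is impossible.
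\end{proof}

\section{Lines and faces}\label{sec:faces}

In Sections~\ref{sec:faces} to~\ref{sec:main}, $G$ has real rank at least two and $X$ is a Nagano space which is not a projective space. So $P=R_{\{\alpha\}}$ with $\theta(E)=1$. The root system is reduced, and every root takes the value $-1$, $0$, or $1$ on each $E_x$.

\subsection{The grading by the highest root}

Let $\gL=\gL^{-2}\oplus\dots\oplus\gL^2$ be the eigenspace decomposition of $\ad\theta^\vee$, so that $\gL^{\pm2}=\gL_{\pm\theta}$. Put $d=\dim\gL_\theta$ and $N^\pm=\exp(\gL^{\pm1}+\gL^{\pm2})$, and let $L$ be the centralizer of $\theta^\vee$. The spaces $\gL^{\pm2}$ generate a copy of $\so(d+1,1)$. Let $G_\theta$ be the corresponding group and let $s\in G_\theta$ represent $s_\theta$. A \emph{line} is a $G$-translate of the $d$-sphere
\[
\ell_0=G_\theta x_0=\exp(\gL^{-2})x_0\cup\{sx_0\}.
\]
For non-zero $\nu\in\gL^2$, the map $\ad\nu:\gL^{-1}\to\gL^1$ is bijective, by the representation theory of $\mathfrak{sl}_2$. So $\omega_\nu(w,w')=\kappa(\nu,[w,w'])$ is a symplectic form on $\gL^{-1}$. Write $\dim\gL^{\pm1}=2m$.

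Let $\Delta_\theta$ be the set of simple roots not orthogonal to $\theta$. In type $A_n$ it consists of the two ends of the diagram. Otherwise it is a single root, which has coefficient $2$ in $\theta$. In both cases $\alpha\notin\Delta_\theta$. Let $C$ be the component of $\alpha$ in $\Delta\setminus\Delta_\theta$. The spaces $V^+=\uL\cap\gL^0$ and $V^-=\tau V^+$ generate the simple ideal of $\gL^0$ with diagram $C$. The corresponding group $L_C$ commutes with $G_\theta$.

\begin{lemma}\label{lem:roots}
No root of $\gL^{\pm1}$ is orthogonal to all the roots of $V^+$. No non-zero element of $\uL\cap\gL^1$ commutes with $V^-$, and no non-zero element of $\tau\uL\cap\gL^{-1}$ commutes with $V^+$.
\end{lemma}

\begin{proof}
The roots of $V^+$ have the same span as $C$. In type $A_n$ we have $n\geq3$ and $C=\Delta\setminus\Delta_\theta$, and the first claim is immediate. Otherwise $E-\theta^\vee/2$ lies in the span of the coroots of $C$, and each root of $\gL^{\pm1}$ takes a value in $\mathbb{Z}+1/2$ on it.

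The centralizer of $V^-$ is $\aL$-invariant, so for the second claim consider a root $\beta$ of $\uL\cap\gL^1$. Choose a root $\gamma$ of $V^+$ not orthogonal to it. Since $\beta+\gamma$ is not a root, $\beta(\gamma^\vee)>0$. So non-zero elements of $\gL_{-\gamma}$ act injectively on $\gL_\beta$. The last claim follows by applying $\tau$.
\end{proof}

\subsection{Flags and projections}

By a \emph{flag} we mean a point of $G/LN^+$. Let $b$ be the base flag and $b'=sb$. The flags opposite to $b'$ form the orbit $N^-b$, and every opposite pair is a translate of $(b,b')$. For $c=gb$ put $\eL_c=\Ad(g)\gL_\theta$. Distinct flags have $\eL_c\cap\eL_{c'}=0$, and $c,c'$ are opposite exactly when $\kappa(\eL_c,\eL_{c'})\neq0$.

The stabilizer of $c$ has closed orbits
\[
X_c=\{x\in X:\eL_c\subset\uL_x\},\qquad X_c^*=\{\xi\in X^*:\eL_c\subset\uL_\xi\},
\]
and an open orbit $O_c\subset X$. If $\eL_c=\gL_\beta$ and $x$ is fixed by $A$, then $x\in X_c$ means $\beta(E_x)=1$ and $x\in O_c$ means $\beta(E_x)=-1$. For $x\in O_c$, the closure of $\exp(\eL_c)x$ is a line, obtained by adding one point $\pr_c(x)\in X_c$.

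In the standard position, $X_b=L_Cx_0$ is a flag manifold of $L_C$ and is fixed pointwise by $N^+$. Also $O_{b'}=N^-X_b$, and $\pr_{b'}(ny)=sy$ for $n\in N^-$, $y\in X_b$. We write $\rho(ny)=y$. So for opposite flags, $\pr_{c'}$ and $\pr_c$ restrict to mutually inverse maps between $X_c$ and $X_{c'}$.

Let $\eta_0=s\xi_0$, so that $E_{\eta_0}=\theta^\vee-E$ and $\uL\cap\uL_{\eta_0}=\gL_\theta$. Call $y\in X$ and $\eta\in X^*$ \emph{adjacent} if $(y,\eta)$ is a translate of $(x_0,\eta_0)$. Then $\uL_y\cap\uL_\eta=\eL_c$ for a unique $c$, the \emph{flag of the pair}. The flag manifold $X_b^*=L_C\eta_0$ is dual to $X_b$. On $X_b\times X_b^*$, adjacency is transversality for $L_C$, and it is equivalent to $sy$ being transverse to $\eta$. Consequently, for $\eta\in X_c^*$,
\begin{equation}\label{eq:transverse}
x\notin Z_\eta\iff x\in O_c\text{ and }\pr_c(x)\text{ is adjacent to }\eta.
\end{equation}
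For adjacent $y\in X_b$ and $\eta\in X_b^*$ we have
\[
\gL^{-1}=U_y\oplus U_\eta,\qquad U_y=\gL^{-1}\cap\pL_y,\quad U_\eta=\gL^{-1}\cap\pL_\eta.
\]
For $(x_0,\eta_0)$ these are the eigenspaces of $\ad E$ with eigenvalues $0$ and $-1$. Both are abelian, so both have dimension $m$.

\begin{lemma}\label{lem:lines}
A line which is not contained in $Z_\xi$ meets it in exactly one point, and this point is adjacent to $\xi$. In particular, $\Omb$ contains no line.
\end{lemma}

\begin{proof}
We may assume that the line is $\ell_0$ and that $\xi$ is transverse to $x_0$, so $\xi\in\exp(\uL)\xi_0$. The $G_\theta$-module generated by $\uL\cap(\gL^0+\gL^1)$ lies in $\pL$, so it fixes $\ell_0$ pointwise. Hence $\exp\uL$ preserves $\ell_0$, and we may take $\xi=\xi_0$. Then $\ell_0\cap Z_\xi=\{sx_0\}$. For the last claim take $\xi$ interior to $\Omega^*$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
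If $X_c$ meets $O_{c'}$, then $X_{c'}$ meets $O_c$.
\end{lemma}

\begin{proof}
We may assume $\eL_c=\gL_\beta$ and $c'=b$. The flow $\exp(-t\theta^\vee)$ retracts $X_c\cap O_b$ to the compact $A$-invariant set $X_c\cap X_{b'}$, which therefore contains an $A$-fixed point $x$. As $(\beta-\theta)(E_x)=2$, the number $k=\beta(\theta^\vee)$ is $0$, $-1$, or $-2$. The point $y=sx\in X_b$ satisfies $\beta(E_y)=1+k$.

If $k=-2$, then $y\in O_c$. If $k=0$, then $s_\beta y\in X_b\cap O_c$. If $k=-1$, normalize $y=x_0$ and choose a root $\gamma$ of $V^+$ not orthogonal to $\beta$. Then $s_\gamma y\in X_b$ and $\beta(s_\gamma E)\neq0$. Since $\beta+\theta$ is a root, this value is not $1$. So $s_\gamma y\in O_c$.
\end{proof}

\begin{lemma}\label{lem:contains}
If $(y,\eta)\in X_R\times X_R^*$ is an adjacent pair with flag $c$, then $X_c\subset X_R$ and $X_c^*\subset X_R^*$.
\end{lemma}

\begin{proof}
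The groups $P_y\cap R$ and $P_\eta\cap R$ are parabolic. So we may assume that $(y,\eta)=(x_0,\eta_0)$ and that $R$ is defined by some $Y\in\aL$. The roots of $\uL_y$ and of $\uL_\eta$ are non-negative on $Y$. Since $V^+\subset\uL_y$ and $V^-\subset\uL_\eta$, the roots of $V^\pm$ vanish on $Y$. Hence $L_C\subset R$.
\end{proof}

\subsection{Faces of the domain}

By Proposition~\ref{prop:normal}, an inner normal $\nu$ at $p$ lies in $\eL_c$ for a unique flag $c$, and $p\in X_c$. We call such flags \emph{normal}. Their closure $\Bc$ is a compact $\Gamma$-invariant set of flags.

\begin{lemma}\label{lem:normal_flag}
Every flag is opposite to some normal flag. If $c$ is normal, then:
\begin{enumerate}
\item $\Omega^\sharp\cap X_c^*$ has interior in $X_c^*$.
\item There are $g_n\in\Gamma$ and a flag $c^-$ such that $g_n\to c$, locally uniformly with derivatives, on the set of flags opposite to $c^-$.
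\item If $X_{c'}$ meets $O_c$, then $O_c$ contains the interior of $X_{c'}\cap\Omb$ in $X_{c'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If no normal flag is opposite to $c'$, then $\eL_{c'}\subset\hL$ by Lemma~\ref{lem:bony}. So $\Omb$ contains a line, which is impossible.

Now normalize as in Proposition~\ref{prop:normal}. Then $c=b$, $\beta=\theta$, and $\xi=\eta_0$. So (1) follows from Lemmas~\ref{lem:limit} and~\ref{lem:contains}. If some $\gamma\in\Delta_\theta$ were not in $\Theta$, then $\exp\gL_{-\gamma}\subset P\cap R$. By~\eqref{eq:ray} we would get $[\gL_{-\gamma},\nu]=0$, although $\theta(\gamma^\vee)>0$. So $\Delta_\theta\subset\Theta$. Hence $a_n$ contracts $N^-$ and $h$ fixes $b$, which gives (2) with $c^-=h'^{-1}b'$.

A point of $X_{c'}\cap O_c$ is transverse to a dense subset of $X_c^*$, and so to some $\eta\in\Omega^\sharp\cap X_c^*$. Then (3) follows from Lemma~\ref{lem:hurwitz} and~\eqref{eq:transverse}.
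\end{proof}

\begin{proposition}\label{prop:faces}
If $c\in\Bc$, then $\Omega\subset O_c$ and $X_c\cap\Omb=\overline{\pr_c(\Omega)}$. The interior $F(c)$ of this set is a proper domain in $X_c$. If $c,c'\in\Bc$ are opposite, then $\pr_{c'}F(c)=F(c')$.
\end{proposition}

\begin{proof}
By compactness $\Omega^*$ meets $X_c^*$ for all $c\in\Bc$, so $\Omega\subset O_c$. We claim that $\pr_c(\Omega)\subset\Omb$. By continuity in $c$, it is enough to treat the flag of an inner normal $\nu$ at a point $p$. In standard position, $\exp(tz)p\in\Omega$ when $z\in\gL^{-2}$, $\kappa(\nu,z)>0$, and $t>0$ is small. So $p\in\pr_c(\Omega)$. Since $\pr_c(\Omega)$ is connected, it suffices to show that each $p_1\in\pr_c(\Omega)\cap\Omb$ is interior to $X_c\cap\Omb$.

Since $p_1\notin O_c$, we have $p_1\in\partial\Omega$. Let $R$ and $\xi$ be given by Lemma~\ref{lem:limit} at $p_1$. Some line through $p_1$ meets $\Omega$, so $(p_1,\xi)$ is adjacent by Lemma~\ref{lem:lines}. Let $c_1$ be its flag. By Lemma~\ref{lem:contains}, $p_1$ is interior to $X_{c_1}\cap\Omb$. So we need only show that $c_1=c$.

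As $p_1\notin O_c$, Lemma~\ref{lem:normal_flag}(3) gives $X_{c_1}\cap O_c=\emptyset$. By Lemma~\ref{lem:symmetry}, $X_c\cap O_{c_1}=\emptyset$, and so $p\in Z_\xi$. Some line through $p$ meets $\Omega$, so $(p,\xi)$ is adjacent too. The orbit $P_\xi p\subset Z_\xi$ avoids $\Omega$, and hence $\nu\in\uL_p\cap\uL_\xi$. So the flag of $(p,\xi)$ is $c$. Therefore $\eL_c\subset\uL_{p_1}\cap\uL_\xi=\eL_{c_1}$, and the claim follows.

Given $c\in\Bc$, there is an opposite $c'\in\Bc$, and for any such $c'$
\[
\pr_{c'}(X_c\cap\Omb)\subset\overline{\pr_{c'}(\Omega)}\subset X_{c'}\cap\Omb.
\]
The same holds with $c$ and $c'$ exchanged. The two projections are mutually inverse, so all these inclusions are equalities. The set $F(c)$ is connected because $\pr_c(\Omega)$ is dense in it.

Finally take $c=b$. A generic interior point of $\Omega^*$ has the form $ns\eta$ with $n\in N^+$ and $\eta\in X_b^*$. It is transverse to $\overline{F(b)}$, so $\eta$ is adjacent to every point of $\overline{F(b)}$. These $\eta$ fill an open set, so $F(b)$ is proper.
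\end{proof}

Let $F^*(c)$ be the set of $\eta\in X_c^*$ which are adjacent to every point of $\overline{F(c)}$. It is open and non-empty, and $F^*(c)\subset\Omega^*$ by~\eqref{eq:transverse}.

\begin{lemma}\label{lem:opposite}
Let $c$ be the flag of an inner normal at $p$, and let $c'\in\Bc$. If $p\in O_{c'}$ and $\pr_{c'}(p)\in F(c')$, then $c$ and $c'$ are opposite.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:symmetry} and~\ref{lem:normal_flag}(3), the point $y=\pr_{c'}(p)$ lies in $O_c$. The intersection of the stabilizers of $p$ and $c$ is parabolic. So we may assume that $A$ fixes $p$, $c$, and $c'$, with $\eL_c=\gL_\beta$ and $\eL_{c'}=\gL_{\beta'}$. Then $E_y=E_p+\beta'^\vee$, $\beta(E_p)=1$, and $\beta(E_y)=-1$. So $\beta(\beta'^\vee)=-2$. Both roots are long, so $\beta=-\beta'$.
\end{proof}

\section{Constructing unipotent automorphisms}\label{sec:unipotent}

Consider an opposite pair of flags in $\Bc$, normalized to be $(b,b')$. Put $F=F(b)$, so that $\Omega\subset\rho^{-1}(F)$. Define
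\[
\Nc^-=\{n\in N^-:nb\in\Bc\},\qquad\Nc^+=\{n\in N^+:nb'\in\Bc\}.
\]
Let $\wL^\pm$ be the span of the $\gL^{\pm1}$-components of $\log\Nc^\pm$. Replacing $b$ by $nb$ with $n\in\Nc^-$ translates these components by an element of $\wL^-$. So $\delta(b')=\dim\wL^-$ depends only on $b'$, and similarly $\delta(b)=\dim\wL^+$.

\begin{lemma}\label{lem:span}
Suppose $\Yc\subset N^-$ is a semi-algebraic submanifold containing $\Nc^-$. Then for some $y\in X_b$ the natural map $\Yc\to\gL^{-1}/U_y$ is a submersion at some point.
\end{lemma}

\begin{proof}
The quotient $\mathcal V=O_{b'}/\exp(\gL^{-2})$ is the vector bundle over $X_b$ with fibers $\gL^{-1}/U_y$. For $x\in\Omega$, the orbit $\exp(\gL^{-2})x$ meets $\partial\Omega$ by Lemma~\ref{lem:lines}. It does so in $\rho^{-1}(F)$, at a limit of points which carry inner normals. By Lemma~\ref{lem:opposite}, those points lie in $\Nc^-X_b$. So the closure of the image of $\Yc\times X_b\to\mathcal V$ has interior. This image is semi-algebraic, so it has interior itself. Now apply Sard's theorem.
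\end{proof}

\begin{proposition}\label{prop:moufang}
If $\delta(b')\leq m$, then $\dim\wL^-=m$ and $\wL^-\subset\hL$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:span} to the group $S_0=\exp(\wL^-+\gL^{-2})$. It shows that $\gL^{-1}=\wL^-\oplus U_y$ for some $y$, and so for all $y$ in an open dense subset $F_0\subset F$. Then $(n,y)\mapsto ny$ is a diffeomorphism $S_0\times F_0\to\rho^{-1}(F_0)$.

For $w\in\wL^-$, consider the flow $ny\mapsto n\exp(tw)y$. Let $\nu$ be an inner normal at $ny$. By Lemma~\ref{lem:opposite} its flag is $n_1b$ with $n_1\in\Nc^-\subset S_0$. Since $ny\in n_1X_b$, we get $n_1=n$. So $\nu\in\Ad(n)\gL^2$ and $\kappa(\nu,\Ad(n)w)=0$.

By Lemma~\ref{lem:bony}, the set $\Omega\cap\rho^{-1}(F_0)$ is invariant under right multiplication by $S=\exp(\wL^-+[\wL^-,\wL^-])$. This subgroup is normal in $S_0$, so the set is also invariant under left multiplication by $S$. Hence $S$ preserves $\Omb$, and $S\subset\Gamma$ by~\eqref{eq:regular}.
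\end{proof}

Say that a tangent vector at $b$ is \emph{tangent to $\Bc$} if it annihilates every real analytic function, defined near $b$, which vanishes on $\Bc$. Let $\mathfrak t$ be the space of such vectors in $\gL^{-1}$.

\begin{proposition}\label{prop:holonomy}
If $\mathfrak t+U_y=\gL^{-1}$ for some $y\in F$, then $\delta(b)\leq m$.
\end{proposition}

\begin{proof}
Let $J$ be the stabilizer of $F$ in $L$. It is a closed subgroup; let $\mathfrak j$ be its Lie algebra. Fix $n_+\in\Nc^+$, and let $e$ be the $\gL^1$-component of its logarithm. For $n\in N^-$ near the identity, write
\[
n_+^{-1}n\in N^-\mu(n)N^+,\qquad\mu(n)\in L.
\]
Suppose $n\in\Nc^-$. Consecutive flags in the cycle $b,\,b',\,nb,\,n_+b',\,b$ are opposite. The composition of the four projections is
\[
y\mapsto sy\mapsto ny\mapsto n_+s\mu(n)y\mapsto\mu(n)y.
\]
So $\mu(n)\in J$ by Proposition~\ref{prop:faces}. The derivative of $\mu$ at the identity in the direction $w\in\gL^{-1}$ is the $\gL^0$-component of $\Ad(n_+^{-1})w$, which is $-[e,w]$. Near the identity $J$ is defined by analytic equations. Therefore
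\begin{equation}\label{eq:bracket}
[\wL^+,\mathfrak t]\subset\mathfrak j.
\end{equation}

Normalize $y=x_0$. Since $\dim(\uL\cap\gL^1)=m$, it is enough to show that $\wL^+\cap\uL=0$. Let $e\in\wL^+\cap\uL$, and choose $w\in\mathfrak t$ with $w+\tau e\in U_y$. Then $[e,w]\in[e,-\tau e]+V^+$. So $[e,w]\in\mathfrak j$ fixes $y$, and it acts on $T_yX_b=V^-$ by $\ad[e,-\tau e]$. For the inner product $-\kappa(\cdot,\tau\cdot)$ and $v\in V^-$ we have $[\tau e,v]=0$, and hence
\[
\langle[[e,-\tau e],v],v\rangle=-\|[e,v]\|^2.
\]
The automorphism group of the proper domain $F\subset X_b$ has compact point stabilizers, so this operator has trace zero. Hence $[e,V^-]=0$, and $e=0$ by Lemma~\ref{lem:roots}.
\end{proof}

\begin{proposition}\label{prop:exists}
Some $c\in\Bc$ satisfies $\delta(c)\leq m$.
\end{proposition}

\begin{proof}
Let $M$ be the Zariski closure of $\Gamma$ in $G$. Its orbits on flags are semi-algebraic submanifolds, and the boundary of an orbit consists of orbits of smaller dimension. Call $c\in\Bc$ \emph{generic} if $\dim Mc$ is maximal among points of $\Bc$. This is an open condition in $\Bc$, so there is a generic normal flag $c$.

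\emph{Step 1: a contracting element.} Take $g_n$ and $c^-$ from Lemma~\ref{lem:normal_flag}(2), and take $c_1\in\Bc$ opposite to $c^-$. Then $c\in\overline{Mc_1}$, so $c\in Mc_1$ by maximality. By Zariski density, $g'c$ is opposite to $c^-$ for some $g'\in\Gamma$. For large $n$, the element $g=g_ng'$ contracts a small neighborhood of $c$ into itself. Its attracting fixed point is a generic point of $\Bc$; normalize it to be $b$.

The inverse $g^{-1}$ acts as a contraction on the cell of flags opposite to $b$. This cell meets $\Bc$, so the fixed point lies in $\Bc$; normalize it to be $b'$. Now $g\in L$, and the eigenvalues of $\Ad g$ on $\gL^{-1}+\gL^{-2}$ have modulus less than one.

Let $\Yc=\{n\in N^-:nb\in Mb\}$ and $T=T_b(Mb)\subset\gL^{-1}+\gL^{-2}$. If $n\in\Nc^-$, then $g^knb\to b$, so $b\in Mnb$ by maximality. Thus $\Nc^-\subset\Yc$.

\emph{Step 2: $(T\cap\gL^{-1})+U_y=\gL^{-1}$ for some $y\in F$.} Consider the subalgebra of the Lie algebra of $M$ which is contracted by $\Ad g$. It lies in $\gL^{\leq0}$ and maps onto $T$. The corresponding group fixes $b'$, and its orbit through $b$ is a $g$-invariant neighborhood of $b$ in $\Yc b$. So this orbit is all of $\Yc b$. The construction in Lemma~\ref{lem:span} is equivariant under the stabilizer of $b'$. Hence $T$ maps onto $\gL^{-1}/U_y$ for some $y\in X_b$, and so for some $y\in F$.

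The hyperbolic part of $g$ is conjugate in $L$ to some $\exp Y$, with $Y\in\aL$ positive on the roots of $N^+$. If $\beta$ is a root of $\gL^1$, so is $\theta-\beta$, and thus $\beta(Y)<\theta(Y)$. So $\Ad g$ has no common eigenvalue on $\gL^{-1}$ and $\gL^{-2}$. Since $T$ is invariant, $T=(T\cap\gL^{-1})\oplus(T\cap\gL^{-2})$.

\emph{Step 3: $T$ is tangent to $\Bc$.} Let $\phi$ be analytic near $b$ and vanish on $\Bc$. Use exponential coordinates on $N^-b$, in which $g$ is linear. Group the Taylor series as $\phi=\sum\phi_j$, where $\phi_j$ is a polynomial in the sum of the generalized eigenspaces of $g$ of modulus $\lambda_j$, and $\lambda_1>\lambda_2>\cdots$.

For $v\in\Bc\cap N^-b$ we have $\phi(g^kv)=0$ for large $k$. Suppose $\phi_i$ vanishes on $\Bc\cap N^-b$ for all $i<j$. Then $\phi_j(g^kv)=O(\lambda^k)$ for some $\lambda<\lambda_j$. This is a linear recurrence sequence whose characteristic roots have modulus $\lambda_j$, so it is identically zero. By induction every $\phi_j$ vanishes on $\Gamma b\cap N^-b$. By Zariski density it vanishes on $\Yc b$. So $d\phi(T)=0$.

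Proposition~\ref{prop:holonomy} now gives $\delta(b)\leq m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By Theorem~\ref{thm:nagano} we are in the setting of the last two sections. Write $\hL^i=\hL\cap\gL^i$. For adjacent $y\in X_b$ and $\eta\in X_b^*$, decompose $w\in\gL^{-1}$ as $w_y+w_\eta$ according to $U_y\oplus U_\eta$. For $z\in\gL^{-2}$,
\[
\exp(w+z)y=\exp(w_\eta)\exp\left(z+\tfrac12[w_y,w_\eta]\right)y.
\]
Since $y\in Z_\eta$ and $\exp(w_\eta)$ fixes $\eta$, we obtain
\begin{equation}\label{eq:hit}
\exp(w)\exp\left(-\tfrac12[w_y,w_\eta]\right)y\in Z_\eta.
\end{equation}

\begin{lemma}\label{lem:definite}
Suppose $b\in\Bc$, $y\in F(b)$, $\eta\in F^*(b)$, and $\dim\hL^{-1}\geq m$. Suppose $\nu\in\gL^2$ is non-zero, and that $\exp(tz)y\in\Omega$ for small $t>0$ whenever $z\in\gL^{-2}$ and $\kappa(\nu,z)>0$. Then:
\begin{enumerate}
\item $\gL^{-1}=\hL^{-1}\oplus U_y$.
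\item The form $q(w)=\omega_\nu(w_y,w_\eta)$ is positive definite on $\hL^{-1}$.
\item $[\hL^{-1},\hL^{-1}]=\hL^{-2}=\gL^{-2}\cap\nu^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\hL^{-1}\cap U_y$ is nilpotent and fixes the points $\exp(tz)y\in\Omega$. It is zero because $\Gamma$ acts properly. This proves (1).

As $y\notin\Omega$, we have $\kappa(\nu,\hL^{-2})=0$. So $\hL^{-1}$ is isotropic for $\omega_\nu$, and the bilinear form $\omega_\nu(w_y,w'_\eta)$ is symmetric on it. By (1), its kernel is $\hL^{-1}\cap U_\eta$. Applying~\eqref{eq:hit} to small multiples of $w\in\hL^{-1}$ shows that $q(w)\geq0$.

Normalize $(y,\eta)=(x_0,\eta_0)$ and suppose $w\in\hL^{-1}\cap U_\eta$. For small $v\in V^+$, the point $\eta'=\exp(v)\eta$ lies in $F^*(b)$, and $U_{\eta'}=\{u+[v,u]:u\in U_\eta\}$. The form attached to $\eta'$ takes the value $-\omega_\nu([v,w],w)$ at $w$. This is non-negative and linear in $v$, so it is zero. Hence $w$ lies in the kernel of that form, which means $[v,w]=0$. Lemma~\ref{lem:roots} gives $w=0$, proving (2).

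Let $\nu_1\in\gL^2$ be non-zero and orthogonal to $[\hL^{-1},\hL^{-1}]$. Then $\omega_{\nu_1}(w_y,w'_\eta)$ is symmetric on $\hL^{-1}$. It is non-degenerate, since $\hL^{-1}$ is complementary to both $U_y$ and $U_\eta$. So its signature is locally constant in $\nu_1$. The signatures at $\nu$ and $-\nu$ differ. Hence the space of such $\nu_1$ is one-dimensional, which proves (3).
\end{proof}

\subsection{The grading element preserves the domain}

By Proposition~\ref{prop:exists} and Lemma~\ref{lem:normal_flag}, we may assume that $b'\in\Bc$, that $\delta(b')\leq m$, and that $b$ is the flag of an inner normal $\nu$ at $p=x_0$. We may also assume $\eta_0\in F^*(b)$. By Proposition~\ref{prop:moufang} and Lemma~\ref{lem:definite}, $\hL^{-1}=\wL^-$. Put $S=\exp(\hL^{-1}+\hL^{-2})\subset\Gamma$.

We claim that $\Nc^-=S$. Since $S\subset\Nc^-\subset S\exp(\gL^{-2})$, it is enough to consider $\zeta\in\gL^{-2}$ with $c=\exp(\zeta)b\in\Bc$. Proposition~\ref{prop:faces} gives $F(c)=\exp(\zeta)F$, so $\exp(\zeta)\eta_0\in F^*(c)\subset\Omega^*$. For $y$ near $p$, the form attached to $(y,\eta_0)$ is still positive definite on $\hL^{-1}$. Translate~\eqref{eq:hit} by the central element $\exp\zeta$ and use invariance under $S$. We find that
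\begin{equation}\label{eq:halfspace}
\exp(z)y\notin\Omega\quad\text{if $y$ is near $p$ and }\kappa(\nu,z)\leq\kappa(\nu,\zeta).
\end{equation}
The points $S\exp(z)y$, with $y$ near $p$, fill an open set. So $\exp(z)p\in\Omb$ implies $\kappa(\nu,z)\geq\kappa(\nu,\zeta)$. This holds for $\zeta$ and also for $0$, while both $p$ and $\exp(\zeta)p$ lie in $\Omb$. Hence $\kappa(\nu,\zeta)=0$, so $\zeta\in\hL^{-2}$. This proves the claim.

By Lemma~\ref{lem:opposite}, every inner normal at a point of $\rho^{-1}(F)$ now has the form $\Ad(n)\nu_1$, with $n\in S$ and $\nu_1\in\gL^2\cap\hL^\perp$. Since $\Ad(n^{-1})\theta^\vee\in\theta^\vee+\hL$, this normal is orthogonal to $\theta^\vee$. The flow of $\theta^\vee$ preserves $\rho^{-1}(F)$, so Lemma~\ref{lem:bony} gives $\theta^\vee\in\hL$. Together with~\eqref{eq:halfspace}, this yields
\begin{equation}\label{eq:ball}
\Omega\cap\ell_0=\{\exp(z)p:z\in\gL^{-2},\ \kappa(\nu,z)>0\}.
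\end{equation}

\subsection{The subalgebra $\hL$ is symmetric}

The space $\hL^{-1}$ is tangent to $\Bc$ at $b$, so $\delta(b)\leq m$ by Proposition~\ref{prop:holonomy}. Proposition~\ref{prop:moufang}, with the flags exchanged, gives $\dim\hL^1\geq m$.

Put $\nu'=-\tau\nu$, so that $[\nu,\nu']=\lambda\theta^\vee$ with $\lambda>0$. For non-zero $e\in\gL^2$, a computation in $\mathrm{SL}_2(\Rb)$ shows that $\exp(e)sp=\exp(z)p$, where $z$ is a positive multiple of $-\tau e$. So by~\eqref{eq:ball}, $\exp(e)sp\in\Omega$ exactly when $\kappa(\nu',e)>0$. Hence Lemma~\ref{lem:definite} applies at $b'$ to $(sp,\xi_0,\nu')$. It gives $\dim\hL^1=m$ and $\hL^2=\gL^2\cap\nu'^\perp$, and a form $q'$ on $\gL^1$ which is positive definite on $\hL^1$.

Let $\qL=\hL^\perp$. Since $\theta^\vee\in\hL$, both $\hL$ and $\qL$ are graded. By counting dimensions,
\[
\qL^2=\Rb\nu,\qquad\qL^{-2}=\Rb\nu',\qquad\qL^1=[\nu,\hL^{-1}],\qquad\qL^{-1}=[\nu',\hL^1].
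\]
For $w\in\hL^{-1}$, the components of $[\nu,w]$ which fix $sp$ and $\xi_0$ are $[\nu,w_p]$ and $[\nu,w_{\eta_0}]$. Therefore
\[
q'([\nu,w])=\kappa\big(\nu',[[\nu,w_p],[\nu,w_{\eta_0}]]\big)=\lambda\,\kappa(w_p,[\nu,w_{\eta_0}])=-\lambda\,q(w).
\]
So $q'$ is negative definite on $\qL^1$, and $\gL^1=\hL^1\oplus\qL^1$. Taking annihilators gives $\gL^{-1}=\hL^{-1}\oplus\qL^{-1}$.

Next, $[\nu,\qL]\subset\hL$. Indeed $[\nu,\qL^{-2}]=\Rb\theta^\vee$ and $[\nu,\qL^{-1}]=\hL^1$. Also $[\nu,\qL^0]\subset\hL^2$, because $\kappa([\nu,\qL^0],\nu')=\kappa(\qL^0,\lambda\theta^\vee)=0$. In the same way $[\nu',\qL]\subset\hL$. So the $\hL$-module
\[
\qL'=\{v\in\qL:[v,\qL]\subset\hL\}
\]
contains $\nu$, $\nu'$, and $\qL^{\pm1}$. Thus $\hL+\qL'$ is a subalgebra containing $\gL^{\pm1}$. These two spaces generate a subalgebra which contains $\gL^{\pm2}$ and is normalized by $\gL^0$, so they generate $\gL$. Since $\dim\hL+\dim\qL=\dim\gL$, we conclude that
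\[
\gL=\hL\oplus\qL,\qquad[\qL,\qL]\subset\hL.
\]
So $\hL$ is the fixed algebra of an involution $\sigma$ of $\gL$.

\subsection{Identifying the domain}

Let $x\in\Omega$. By~\cite[Theorem 1]{M1979}, every minimal parabolic subalgebra contains a $\sigma$-stable maximal abelian subspace of the $(-1)$-eigenspace of some Cartan involution commuting with $\sigma$. So after a new normalization we may assume that $x=x_0$, $\sigma\tau=\tau\sigma$, and $\sigma\aL=\aL$.

The stabilizer of $x$ in $\Gamma$ is compact, so $\hL\cap\pL$ contains no non-zero $v$ with $\tau v=-v$. Hence $\sigma=-1$ on $\aL$. Then $\sigma\uL=\tau\uL$ and $\hL+\pL=\gL$. So every orbit of the identity component $\Gamma^0$ in $\Omega$ is open, and $\Omega=\Gamma^0x_0$.

The involution $\iota=\sigma\tau$ preserves each root space. If $\gamma\in\Delta\setminus\{\alpha\}$, $e\in\gL_\gamma$, and $\iota e=-e$, then $e-\tau e\in\hL\cap\pL$, and so $e=0$. Thus $\iota=1$ on these root spaces.

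Suppose $\iota$ fixes a subspace of $\gL_\theta$ of dimension $k\geq1$. Then $\hL$ contains $e+\tau e$ for $e$ in this subspace, and $e-\tau e$ for $e$ in its orthogonal complement. These elements generate $\so(k+1)\oplus\so(d-k,1)$, whose orbit through $x_0$ is dense in $\ell_0$. This contradicts Lemma~\ref{lem:lines}. So $\iota=-1$ on $\gL_\theta$.

The fixed space of $\iota$ in $\uL$ is invariant under all simple root spaces and meets $\gL_\theta$ trivially, so it is zero. Therefore $\iota=-1$ on $\uL$ and on $\tau\uL$, which generate $\gL$. So $\iota=\varepsilon$ and $\sigma=\tau\varepsilon$, and $\Omega$ is standard. \qed

\section{Proof of Theorem~\ref{thm:divisible}}\label{sec:divisible}

After Theorem~\ref{thm:main}, only groups of rank one and projective spaces remain. Let $\Lambda\leq\Gamma$ be discrete and co-compact on $\Omega$. It is finitely generated and linear, so by Selberg's lemma we may assume it is torsion-free.

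\subsection{Rank one}

Suppose $X$ is the boundary of a hyperbolic space $\mathcal H$ over $\Cb$, $\Hb$, or $\Ob$, of dimension at least two over that algebra. We show that $\Omega$ cannot exist. The argument adapts the known proofs that quotients of $\mathcal H$ have one large end; see~\cite{C1992,CP2004,KLZ2008}.

The limit set of $\Lambda$ lies in $\partial\Omega$, so $\Lambda$ acts properly on $\mathcal H\cup\Omega$. Choose a smooth $\Lambda$-invariant function $\chi:\mathcal H\cup\Omega\to[0,1]$ which equals $1$ near $\Omega$ and has co-compact support. Then $d\chi$ has compact support in $M=\Lambda\backslash\mathcal H$. Let $u$ be the Poisson integral of the indicator function of $\Omega$. It descends to $M$, and $0<u<1$.

Exhaust $M$ by compact smooth domains $M_j$, and let $h_j$ be harmonic on $M_j$ with boundary values $\chi$. The energy of $h_j$ is at most that of $\chi$. The maximum principle, applied off the support of $d\chi$, gives $|h_j-\chi|\leq C\min(u,1-u)$ with $C$ independent of $j$. So a subsequence converges to a harmonic function $h$ of finite energy. Its lift tends to $1$ at points of $\Omega$ and to $0$ at points of $X\setminus\Omb$.

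Let $\omega$ be the parallel form on $\mathcal H$ of degree $2$, $4$, or $8$, respectively. Then $\omega\wedge dh$ is an $L^2$ harmonic form on the complete manifold $M$, so it is co-closed (compare~\cite[Theorem 3.1]{KLZ2008}). Since $h$ is harmonic, this says that its Hessian, acting as a derivation, annihilates $\omega$.

Over $\Hb$ and $\Ob$ the linear stabilizer of $\omega$ is compact, so the Hessian vanishes~\cite{C1992}. Then $dh$ is parallel, hence zero. Over $\Cb$ the function $h$ is pluriharmonic on the ball. So $h=1$ on every affine disc whose boundary circle lies in $\Omega$. These discs fill an open set, so $h\equiv1$. Either conclusion contradicts the boundary values of $h$.

\subsection{Complex projective space}

This case follows from known results. The Bergman kernel shows that $M=\Lambda\backslash\Omega$ has ample canonical bundle. By the theorem of Aubin and Yau it carries a K\"ahler--Einstein metric. A compact K\"ahler--Einstein manifold with a holomorphic projective structure has constant holomorphic sectional curvature~\cite{KO1980}, so $M$ is a ball quotient. In dimension at least two, a compact ball quotient has only one projective structure compatible with its complex structure, by a theorem of Mok and Yeung (see~\cite{K2001}). So $\Omega$ is a ball.

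\subsection{Convex domains}

Let $X$ be a conformal sphere, $\Hb P^n$, or $\Ob P^2$, and suppose $\Omega$ is bounded and convex in $\Ab=X\setminus Z_{\xi_0}$. We use only that $\Gamma$ acts co-compactly. We keep the notation for lines and flags; a sphere is its own unique line. Elements of $P^-$ act affinely on $\Ab$ and restrict to similarities between lines. We begin with a rescaling argument in the manner of Frankel~\cite{F1989}.

\emph{Step 1: rescaling.} Suppose $\Omega$ contains a Euclidean ball $B$ of a line $\ell$, and that $p\in\partial B\cap\partial\Omega$. Such configurations exist: take a ball of $\Ab$ touching $\partial\Omega$ from inside. Let $x_j\to p$ along a radius of $B$, and choose $g_j\in\Gamma$ with $g_jx_j$ in a compact subset of $\Omega$. The pairs $(g_jx_j,g_j\xi_0)$ stay in a compact set of transverse pairs. So along a subsequence there are $k_j\to k$ in $G$ such that $A_j=k_jg_j$ sends $(x_j,\xi_0)$ to $(x_0,\xi_0)$. The domains $k_j\Omega=A_j\Omega$ are convex in $\Ab$, and hence so is $k\Omega$.

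We may assume $A_j\ell\to\ell'$. The points $A_jp$ stay away from $x_0$. The radius of $A_jB$, divided by the distance from $x_0$ to $A_jp$, tends to infinity. Since $k\Omb$ contains no line, a subsequence of $A_jp$ converges to some $p'\in\Ab$, and $A_jB$ converges to a half-space of $\ell'$. By convexity, $k\Omega\cap\ell'$ is a half-space, and $k\Omega$ is invariant under the translations parallel to its boundary. When $X$ is a sphere, this shows that $\Omega$ is a round ball.

From now on $X$ is a projective space and $d\in\{4,8\}$. A flag $c$ is a point $x_c$ together with a hyperplane $\pi_c$ containing it. Call $c$ \emph{active} if $\pi_c\in\Omega^*$ and $\dim(\hL\cap\eL_c)\geq d-1$. This condition is closed and $\Gamma$-invariant.

\emph{Step 2: two opposite active flags.} Step 1 produces an active flag $c$ and a line meeting $\Omega$ in a round ball $B$ with $x_c\in\partial B$. Repeat Step 1 with this ball and $p=x_c$. Then $k\Omega$ has the active flags $(\ell'\cap Z_{\xi_0},\xi_0)$ and, along a subsequence, $\lim A_jc=(p',\pi')$. The hyperplane $\pi'$ misses $k\Omega$, so it meets $\ell'$ only at $p'$. Hence the two flags are opposite.

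Replace $\Omega$ by an affine image of $k\Omega$ so that these flags become $b'$ and $b$. Then $\Omega\cap\ell_0$ is a round ball, preserved by $\hL^{2}$ and $\hL^{-2}$. These two spaces generate its stabilizer $\so(d,1)$. So $\hL$ contains $\theta^\vee$ and a copy of $\so(d-1)$ centralizing it. In particular, $\hL$ is graded.

\emph{Step 3: the orbit $\Gamma^0x_0$ spans $X$.} Let $\Pi$ be the projective subspace it spans. Then $\Pi$ is $\Gamma^0$-invariant and contains $\ell_0$, so it meets $\Omega$. If $c$ is active, then $\hL\cap\eL_c$ moves a point of $\Pi\cap\Omega$ along the line joining it to $x_c$. So $x_c\in\Pi$. Conversely, each point of $\Gamma^0x_0$ has the form $x_c$ with $c$ active. Thus $\Pi$ is the span of these points and is $\Gamma$-invariant.

Now let $p$ be an extreme point of $\Omb$ in a chart where $\Omega$ is bounded and convex. In Lemma~\ref{lem:limit}, the projective subspace $X_R$ must be $\{p\}$. So $p$ is a limit of every $\Gamma$-orbit in $\Omega$, and $p\in\Pi$. The extreme points span, so $\Pi=X$.

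\emph{Step 4: conclusion.} Near $x_0$, the orbit $\Gamma^0x_0$ is $\exp(\hL^{-1}+\hL^{-2})x_0$. By Step 3, the image of $\hL^{-1}$ in $\gL^{-1}/U_{x_0}=\Kb^{n-1}$ spans over $\Kb$. This image is invariant under $\so(d-1)$. That algebra acts by imaginary scalars when $\Kb=\Hb$, and by the irreducible spin representation when $\Kb=\Ob$. So the image is all of $\Kb^{n-1}$.

As in Lemma~\ref{lem:definite}, $\hL^{-1}\cap U_{x_0}=0$. Hence
\[
\Omega=\exp(\hL^{-1})(\Omega\cap\ell_0)=\{(z,w):\Real z>Q(w)\}
\]
in suitable coordinates, where $Q$ is a real quadratic form. It is invariant under $\so(d-1)$, so it is Hermitian. It is non-negative by convexity, and it is definite because $\Omb$ contains no line. So $\Omega$ is the Siegel model of the ball, which is standard. \qed

\end{document}
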